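\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Denjoy's conjecture on asymptotic functions]{A monotonicity formula on the logarithmic surface with applications to Denjoy's conjecture on asymptotic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following Hosle's variant of the Alt--Caffarelli--Friedman functional, we integrate over sublevel sets of a Neumann Green's function, here on subdomains of the Riemann surface of the logarithm. We apply the resulting monotonicity formula to the conjecture that an entire function of lower order $\mu$ has at most $2\mu$ asymptotic functions of order less than $1/2$. Fenton proved this bound for asymptotic functions of order less than $1/4$. We prove it for order at most $1/3$, and show that it fails for every larger threshold. For each fixed order below $1/2$, we show that the bound does hold once $\mu$ is large, and for disjoint asymptotic paths we find the exact bound. The other tools are a subharmonic gluing construction, an entropy inequality for ultrametrics, and the Cauchy transform.
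\end{abstract}

\maketitle

\section{Introduction}

Hosle \cite{Hosle} recently adapted the monotonicity formula of Alt, Caffarelli, and Friedman \cite{ACF} to curved two-dimensional spaces by taking the Dirichlet integrals over sublevel sets of Green's function. With this choice the eigenvalue estimate becomes the flat Wirtinger inequality, and the geometry enters only through an area. We carry this idea to the Riemann surface of $\log z$ and use it to answer a question about entire functions.

For an entire function $f$, let $M(r,f)=\max_{|z|=r}|f(z)|$. The order and the lower order of $f$ are the upper and lower limits of $\log^+\log^+ M(r,f)/\log r$ as $r\to\infty$. An entire function $a$ is an \emph{asymptotic function} of $f$ if
\[
f(z)-a(z)\to0\qquad\text{as }z\to\infty\text{ along some path }\gamma .
\]
A path will mean a simple, locally finite polygonal arc from $0$ to $\infty$. Allowing general curves gives the same asymptotic functions, by approximation and removal of loops.

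The Denjoy--Carleman--Ahlfors theorem says that a nonconstant entire function of lower order $\mu$ has at most $2\mu$ constant asymptotic functions. Denjoy's conjecture on asymptotic functions, which is Problem 2.3 in Hayman's collection \cite{HL}, asserts the same bound for asymptotic functions of order less than $1/2$. Our first result identifies the true threshold.

\begin{theorem}\label{thmThird}
Let $f$ be an entire function of lower order $\mu$ with $n\ge2$ distinct asymptotic functions of order at most $1/3$. Then $n\le2\mu$. If their orders are less than $1/3$, then
\begin{equation}\label{meantype}
\liminf_{r\to\infty}\frac{\log M(r,f)}{r^{n/2}}>0 .
\end{equation}
On the other hand, for every $\lambda\in(1/3,1/2)$ there is an entire function of order $\lambda/(4\lambda-1)<1$ with two distinct asymptotic functions of order at most $\lambda$.
\end{theorem}

Thus the conjecture is false, whether it is stated with the order or the lower order of $f$. The next result describes the extent of the failure.

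\begin{theorem}\label{thmFinite}
For every $\lambda<1/2$ there is $N(\lambda)<\infty$ such that an entire function of lower order $\mu$ has at most $\max\{2\mu,N(\lambda)\}$ distinct asymptotic functions of order at most $\lambda$. On the other hand, for every $\rho\in(1/2,\infty)$ there is an entire function of order $\rho$ with infinitely many distinct asymptotic functions of order less than $1/2$.
\end{theorem}

In both theorems the paths are arbitrary. They may cross infinitely often, which cannot happen for distinct asymptotic values. We do not determine the best $N(\lambda)$ in this generality, but without crossings we obtain the exact bound.

\begin{theorem}\label{thmDisjoint}
Let $0<\lambda<1/2$. Suppose that an entire function of finite lower order $\mu$ has $n\ge2$ distinct asymptotic functions of order at most $\lambda$, along paths that are pairwise disjoint outside some disc. Then $\mu\ge1/2$ and
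\begin{equation}\label{sharpbound}
n\le\max\left\{2\mu,\ \frac{1-\lambda/\mu}{1-2\lambda}\right\}.
\end{equation}
Conversely, if $n\ge2$, $\lambda$, and $\mu\ge1/2$ satisfy \eqref{sharpbound}, then some entire function of order at most $\mu$ has $n$ distinct asymptotic functions of order at most $\lambda$ along rays.
\end{theorem}

Sublevel sets of Green's function, unlike discs, detect the winding of the paths. This gives an extension of Ahlfors' spiral theorem \cite{Ahlfors} to asymptotic functions.

\begin{theorem}\label{thmSpiral}
Let $f$ have finite lower order $\mu$ and $n\ge2$ distinct asymptotic functions of order at most $\lambda\in(0,1/2)$. Suppose that on one of the paths a continuous branch of the argument satisfies
\begin{equation}\label{spiral}
\arg z=(\kappa+o(1))\log|z|,\qquad\kappa\in\mathbb R,
\end{equation}
and put $s=1+\kappa^2$. If $\lambda\le s/3$, then $n\le2\mu/s$. If the paths are pairwise disjoint outside some disc, then \eqref{sharpbound} holds with $\lambda/s$ and $\mu/s$ in place of $\lambda$ and $\mu$.
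\end{theorem}

The proofs rest on the following construction. We lift the plane, slit along the $j$th path, to a strip $S_j$ of width $2\pi$ in the logarithmic surface, and extend $f-a_j$ by zero outside $S_j$. If no tract of $f$ separates the $i$th and $j$th paths, then the large values of $f$ cancel in the difference of the two extensions. This difference is therefore a slowly growing function supported in $S_i\cup S_j$. In Lemma~\ref{gluing} we repair its jumps, and the monotonicity formula, Proposition~\ref{monotonicity}, then forces $S_i\cup S_j$ to have large area. All the counterexamples come from reversing this construction in Proposition~\ref{examples}.

\section{Review of asymptotic values and asymptotic functions}

The bound on the number of asymptotic values was conjectured by Denjoy \cite{Denjoy} and proved by Ahlfors \cite{Ahlfors} through conformal mapping and the length--area method. Other proofs are due to Beurling \cite{Beurling} and Carleman \cite{Carleman}. Carleman's argument applies Wirtinger's inequality on circles, as does the planar case of \cite{ACF}.

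For asymptotic functions some restriction on growth is needed: every multiple of $\sin\sqrt z/\sqrt z$, a function of order $1/2$, is an asymptotic function of $e^{-z}$. Denjoy obtained the bound $2\rho$ for $f$ of order $\rho$ when the paths are rays and the asymptotic functions have order less than $1/(2+1/\rho)$. Theorem~\ref{thmDisjoint} extends this to all disjoint paths. For general paths, Somorjai \cite{Somorjai} proved the conjectured bound for orders less than $1/30$, and Fenton \cite{Fenton} for orders less than $1/4$. To our knowledge, Fenton's threshold is the best previous one. Further results under additional hypotheses are due to Hinkkanen and Rossi \cite{HR} and Hinkkanen and Miles \cite{HM}.

We use three classical facts, for which we refer to \cite{GM,Hayman}.
\begin{enumerate}
\item[(B)] (Beurling.) If $\gamma$ is a path, the harmonic measure at $z$ of the circle of radius $R$, relative to $\{|z|<R\}\setminus\gamma$, is at most $C(|z|/R)^{1/2}$, with $C$ absolute.
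\item[(W)] (Wiman, Heins.) A subharmonic function on $\mathbb C$ that is bounded above on a path, and is at most $C(1+|z|^\sigma)$ for some $\sigma<1/2$, is constant.
\item[(L)] (Lindel\"of.) Let $g$ be bounded and holomorphic in a Jordan domain on the sphere, and continuous on its closure except at one boundary point. If $g$ has limits at that point along both boundary arcs, then they are equal.
\end{enumerate}
We also use Ramsey's theorem: if the edges of a sufficiently large complete graph are colored with a given number of colors, then some triangle is monochromatic.

\section{Monotonicity of $\Phi$ on the logarithmic surface}

\subsection{The Neumann Green's function}
We identify the logarithmic surface with the $\zeta$-plane, where $z=e^\zeta$, and write $|E|$ for area in this plane.

Throughout this section, $u\ge0$ is a bounded continuous subharmonic function on $\{\Re\zeta<T\}$. In particular $u\in H^1_{\rm loc}$. We assume that $W=\{u>0\}$ is bounded and meets each vertical line in a set of length at most $4\pi$. No regularity or connectivity is required of $W$. Set
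\[
B(t)=\sup_{\Re\zeta<t}u(\zeta).
\]
Fix $\tau<T-2$ with $B(\tau)>0$, and define
\[
W_0=W\cap\{\Re\zeta\le\tau+1\},\qquad W_1=W\cap\{\Re\zeta\ge T-1\},\qquad W_*=W\setminus(W_0\cup W_1).
\]
By the maximum principle, every component of $W$ meets the interior of $W_1$. Let $d\ge T-\tau-2$ be the Euclidean distance between $W_0$ and $W_1$.

Let $g$ minimize the Dirichlet integral among functions in $H^1(W)$ equal to $0$ on $W_0$ and to $1$ on $W_1$. A minimizer with $0\le g\le1$ exists by truncation and weak compactness. It is harmonic in $W_*$ and, by reflection, continuous in $W$. Its energy $F$ is positive, because some component of $W$ meets the interiors of both $W_0$ and $W_1$. The competitor $\min\{1,\operatorname{dist}(\cdot,W_0)/d\}$ gives
\begin{equation}\label{capacity}
F\le|W_*|/d^2 .
\end{equation}
We put $G=\pi g/F$. This is the Neumann Green's function of $W$, with its pole spread over $W_0$ and with $W_1$ in the role of infinity.

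\begin{lemma}\label{levels}
For almost every $t\in(0,\pi/F)$, the set $\{G=t\}$ is a union of smooth open arcs, properly embedded in $W$, and $\int_{\{G=t\}}|\nabla G|\,d\mathcal H^1=\pi$.
\end{lemma}

\begin{proof}
Almost every $t$ is a regular value. Suppose that a regular level set contained a closed curve. The curve and its inside would lie in $\{\tau+1<\Re\zeta<T-1\}$, and making $g$ constant inside the curve would lower the energy. This proves the first assertion.

The variations $g+\varepsilon\phi(g)$, with $\phi\in C_c^1(0,1)$, give $\int\phi'(g)|\nabla g|^2=0$. By the coarea formula, $\int_{\{g=t\}}|\nabla g|\,d\mathcal H^1$ is constant for almost every $t\in(0,1)$. Its integral over $(0,1)$ is $F$, so the constant is $F$.
\end{proof}

\subsection{Proof of monotonicity}
Let $\Omega_r=\{\zeta\in W:G(\zeta)<\log r\}$ and
\[
\Phi(r)=\frac1{r^2}\int_{\Omega_r}|\nabla u|^2 .
\]
The following argument is the one-phase form of the one in \cite[Sections 3 and 4]{Hosle}.

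\begin{proposition}\label{monotonicity}
The function $\Phi$ is nondecreasing on $(1,e^{\pi/F})$.
\end{proposition}

\begin{proof}
By monotone convergence it suffices to treat $y=(u-\varepsilon)^+$ in place of $u$, keeping the same $W$ and $G$. The support of $y$ meets $\{\Re\zeta\le T-1\}$ in a compact subset of $W$.

Parametrize each arc in Lemma~\ref{levels} by the conjugate coordinate $\vartheta$, where $d\vartheta=|\nabla G|\,d\mathcal H^1$. The parameter interval has length at most $\pi$, and $y$ has compact support in it. For almost every level, Wirtinger's inequality gives $\int y^2\,d\vartheta\le\int(\partial_\vartheta y)^2\,d\vartheta$. Let $0<t<t+h<\pi/F$ and $A=\{t<G<t+h,\ \nabla G\ne0\}$. By the coarea formula,
\[
\int_A y^2|\nabla G|^2\le\int_A|\nabla_Ty|^2,
\]
where $\nabla_T$ and $\nabla_N$ denote the components of the gradient tangential and normal to the level sets.

Put $E(t)=\int_{\{G<t\}}|\nabla y|^2$. Let $\phi$ equal $1$ up to $t$, vanish after $t+h$, and be linear in between. Testing $\Delta y\ge0$ against $y\phi(G)$ yields
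\[
E(t)\le\frac1h\int_A y\,\nabla y\cdot\nabla G
\le\frac1{2h}\int_A\bigl(y^2|\nabla G|^2+|\nabla_Ny|^2\bigr)
\le\frac{E(t+h)-E(t)}{2h}.
\]
Thus $E(t+h)\ge(1+2h)E(t)$. Iterating and letting $h\to0$, we find that $e^{-2t}E(t)$ is nondecreasing.
\end{proof}

In terms of suprema, we obtain an estimate of the classical Ahlfors--Beurling type.

\begin{corollary}\label{growth}
We have $B(T)\ge\frac1{16}B(\tau)\exp\bigl(\pi d^2/|W_*|\bigr)$.
\end{corollary}

\begin{proof}
The mean value inequality on unit discs and Wirtinger's inequality on vertical lines give
\[
B(\tau)^2\le\frac1\pi\int_{W_0}u^2\le\frac{16}\pi\int_{W_0}|\nabla u|^2 .
\]
Caccioppoli's inequality, with a cutoff depending only on $\Re\zeta$, gives
\begin{equation}\label{caccioppoli}
\int_{\{\Re\zeta<T-1\}}|\nabla u|^2\le16\pi B(T)^2 .
\end{equation}
For $1<r<e^{\pi/F}$ we have $W_0\subset\Omega_r\subset\{\Re\zeta<T-1\}$. Proposition~\ref{monotonicity} therefore implies $e^{2\pi/F}B(\tau)^2\le256B(T)^2$, and we conclude by \eqref{capacity}.
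\end{proof}

\section{Almost-monotonicity for pairs of asymptotic functions}

\begin{assumption}\label{standing}
The entire function $f$ has finite lower order $\mu$. It has distinct asymptotic functions $a_1,\dots,a_n$, with $n\ge2$, along paths $\gamma_1,\dots,\gamma_n$. Their orders are less than a fixed $\sigma\in(0,1/2)$. We take $s=1$; if $\gamma_1$ satisfies \eqref{spiral}, we may instead take $s=1+\kappa^2$.
\end{assumption}

Unless stated otherwise, $T$ tends to infinity along a sequence on which
\begin{equation}\label{sequence}
\log^+\log^+ M(e^T,f)\le(\mu+o(1))T .
\end{equation}
For a measurable set $X\subset\mathbb C$ we write
\[
\nu_T(X)=\frac1{\pi T}\int_{X\cap\{1<|z|<e^T\}}\frac{dA(z)}{|z|^2},\qquad\text{so that}\quad\nu_T(\mathbb C)=2 .
\]

\subsection{Tracts and channels}

\begin{lemma}\label{tracts}
There is a continuous subharmonic function $v\ge0$ on $\mathbb C$, not identically zero, that vanishes near every $\gamma_j$ and satisfies
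\begin{equation}\label{vbounds}
v\le\log^+|f|+C,\qquad\log|f|\le v+C(1+|z|^\sigma).
\end{equation}
For every $c\ge0$, the set $\{v>c\}$ has at most $2\mu$ components. In particular $\mu\ge1/2$.
\end{lemma}

\begin{proof}
Let $U_R$ solve the Dirichlet problem in $\{|z|<R\}\setminus\gamma_1$ with boundary values $|z|^\sigma$. Since $|z|^\sigma$ is subharmonic, $U_R\ge|z|^\sigma$ and $U_R$ increases with $R$. By (B),
\[
U_R(z)\le|z|^\sigma+C\int_{|z|}^\infty\sigma r^{\sigma-1}(|z|/r)^{1/2}\,dr\le C_\sigma|z|^\sigma .
\]
Hence $U=\lim U_R$ is harmonic off $\gamma_1$ and comparable to $|z|^\sigma$. Choose $A>0$ so that $\log|f|<A(1+|z|^\sigma)$ on all the paths. Set $v=(\log|f|-AU-A)^+$ off $\gamma_1$, and $v=0$ on $\gamma_1$. Then $v$ vanishes near the paths, is subharmonic, and satisfies \eqref{vbounds}. If $v\equiv0$, then (W), applied to $\log^+|f-a_j|$, gives $f=a_j$ for every $j$. This is impossible since $n\ge2$.

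Let $V$ be a component of $\{v>c\}$. Lift $V$ by a branch of the logarithm on $\mathbb C\setminus\gamma_1$, and extend the lift of $v-c$ by zero. Corollary~\ref{growth}, with $\tau>0$ large and fixed, together with \eqref{sequence} and \eqref{vbounds}, gives $\mu\,\nu_T(V)\ge1-o(1)$. The bound on the number of components follows.
\end{proof}

We now normalize the configuration. By Liouville's theorem, $v$ is unbounded on each component of $\{v>c\}$, so the number of components is nondecreasing in $c$. Replacing $v$ by some $(v-c)^+$, we may assume that this number equals $q$ for all $c\ge0$. We call the components $V_1,\dots,V_q$ of $\{v>0\}$ the \emph{tracts}. By joining points of the nested components of $\{v>c\}$ in $V_l$, we obtain a simple polygonal curve $\Gamma_l\subset V_l$ along which $v\to\infty$.

Choose a closed disc about $0$ that meets every $\Gamma_l$. If the $\gamma_j$ are disjoint outside some disc, choose it larger than that one. After a dilation, it is the unit disc. Discard the parts of all the $\Gamma_l$ and $\gamma_j$ that precede their last exits from this disc, and reconnect each $\gamma_j$ to $0$ by a radius. Replace $v$ once more by some $(v-c)^+$, so that it vanishes near the closed unit disc. Each $V_l$ still contains a tail of $\Gamma_l$. Finally, multiply $f$ and the $a_j$ by a small constant, so that
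\begin{equation}\label{small}
|f-a_j|<1\quad\text{on }\gamma_j\cup\{|z|\le1\}.
\end{equation}
These changes preserve Assumption~\ref{standing} and Lemma~\ref{tracts}. We choose the sequence in \eqref{sequence} after making them.

Number the $\Gamma_l$ counterclockwise. They divide $\{|z|>1\}$ into simply connected \emph{channels} $X_1,\dots,X_q$, with $X_l$ between $\Gamma_l$ and $\Gamma_{l+1}$, indices being taken modulo $q$. Each $\gamma_j\cap\{|z|>1\}$ lies in one channel and divides it into two sides. Let $I_l$ be the set of $j$ for which this channel is $X_l$.

In $\{\Re\zeta>0\}$, list the lifts of the curves and channels from bottom to top as $\widetilde\Gamma_l,\widetilde X_l$, $l\in\mathbb Z$, so that $\widetilde X_{l+q}=\widetilde X_l+2\pi i$. For $j\in I_l$, let $\widetilde\gamma_j$ be the lift of $\gamma_j\setminus\{0\}$ that runs through $\widetilde X_l$. Let $S_j$ be the open region between $\widetilde\gamma_j$ and $\widetilde\gamma_j+2\pi i$, and let $L_j:\mathbb C\setminus\gamma_j\to S_j$ be the corresponding branch of the logarithm. The set $S_j\cap\{\Re\zeta>0\}$ consists of the part of $\widetilde X_l$ above $\widetilde\gamma_j$, the closed region from $\widetilde\Gamma_{l+1}$ to $\widetilde\Gamma_{l+q}$, and the part of $\widetilde X_{l+q}$ below $\widetilde\gamma_j+2\pi i$.

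For distinct $i,j\in I_l$, define
\[
D_{ij}=\{z\notin\gamma_i\cup\gamma_j:\ |z|>1,\ L_i(z)\ne L_j(z)\}.
\]
This is the set of points of $X_l$ whose lift to $\widetilde X_l$ is above one of $\widetilde\gamma_i,\widetilde\gamma_j$ and below the other. A point with $|z|>1$ off these two paths has two lifts in $S_i\cup S_j$ if it belongs to $D_{ij}$, and one otherwise. Hence
\begin{equation}\label{area}
|(S_i\cup S_j)\cap\{0<\Re\zeta<T\}|=\pi T\bigl(2+\nu_T(D_{ij})\bigr).
\end{equation}

\begin{lemma}\label{samechannel}
If $i,j\in I_l$ are distinct, then $v=0$ on $D_{ij}$, and $a_i-a_j$ is transcendental.
\end{lemma}

\begin{proof}
The function $L_i-L_j$ is locally constant off $\gamma_i\cup\gamma_j$, and it vanishes on the tails of $\Gamma_1,\dots,\Gamma_q$. It therefore vanishes on every tract. This proves the first assertion.

Suppose that $a_j-a_i$ is a polynomial. Then $g=(f-a_i)/(a_j-a_i)$ tends to $0$ on $\gamma_i$ and to $1$ on $\gamma_j$, so these paths are eventually disjoint. Their tails and a connecting arc bound a Jordan domain $D\subset X_l$, whose closure we may take to be free of zeros of $a_j-a_i$. Let $c$ be the maximum of $v$ on the connecting arc. Each component of $\{v>c\}$ avoids $\partial D$ and meets one of $\Gamma_1,\dots,\Gamma_q$, so it avoids $D$. By \eqref{vbounds}, $\log|g|\le C(1+|z|^\sigma)$ in $D$.

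Since $g$ is bounded on $\partial D\setminus\{\infty\}$, the function $(\log|g|-C')^+$, extended by zero outside $D$, is subharmonic for large $C'$. It vanishes by (W). Thus $g$ is bounded in $D$, which contradicts (L).
\end{proof}

\subsection{Subharmonic gluing}
Define
\[
h_j(\zeta)=f(e^\zeta)-a_j(e^\zeta),\qquad H_j=h_j1_{S_j},\qquad\delta_t(i,j)=\sup_{\Re\zeta<t}|H_i-H_j| .
\]
For distinct $i,j\in I_l$, we claim that
\begin{equation}\label{deltabounds}
\log\delta_t(i,j)\le Ce^{\sigma t}\quad(t\ge0),\qquad\lim_{t\to\infty}\frac{\log\delta_t(i,j)}t=\infty .
\end{equation}
On $S_i\cap S_j$, the difference $H_i-H_j$ is the lift of $a_j-a_i$. A point with $\Re\zeta>0$ that belongs to exactly one of the two strips projects into $D_{ij}\cup\gamma_i\cup\gamma_j$, where $v=0$. So the first estimate follows from \eqref{vbounds}. Next, for $z\notin\gamma_i\cup\gamma_j$,
\[
a_j(z)-a_i(z)=\sum_{e^\zeta=z}(H_i-H_j)(\zeta),
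\]
and at most two terms are nonzero. Hence $\delta_t(i,j)\ge\frac12M(e^t,a_i-a_j)$, and the second assertion follows from Lemma~\ref{samechannel}.

The function $H_i-H_j$ has jumps along curves whose length we do not control. The next lemma removes them without using any geometric information about these curves.

\begin{lemma}\label{gluing}
Let $i,j\in I_l$ be distinct. For each $T$ there is a continuous subharmonic function $u_{ij}\ge0$ on $\{\Re\zeta<T\}$, vanishing outside $(S_i\cup S_j)\cap\{\Re\zeta>0\}$, such that
\[
u_{ij}\le\log^+|H_i-H_j|\le u_{ij}+O(T)
\]
uniformly on this half-plane.
\end{lemma}

\begin{proof}
Let $K$ be the largest of $1$, $\log M(e^T,f-a_i)$, and $\log M(e^T,f-a_j)$. By \eqref{sequence}, $\log K=O(T)$. To the index $j$ we attach two pairs $(x_j,w_j)$:
\begin{align*}
&(h_j,\ 5K|h_j|^{1/K}),&&\text{admissible at points of }S_j,\\
&(0,\ 5K+1),&&\text{admissible where }\zeta\notin S_j\text{ or }|h_j|<3 .
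\end{align*}
Do the same for $i$. At each point, maximize over admissible pairs to define
\[
Z=\max\bigl(|x_i-x_j|+w_i+w_j\bigr).
\]
Each expression in the maximum is a sum of continuous logarithmically subharmonic functions, and so is logarithmically subharmonic.

We check that locally the maximum can be taken over a fixed set of choices. Switching between the two pairs for $j$ changes $|x_i-x_j|$ by at most $|h_j|$. Admissibility changes only on $\partial S_j$ and on $S_j\cap\{|h_j|=3\}$.

Near a point of $\partial S_j$ we have $|h_j|<1$, by \eqref{small}. There the second pair is admissible throughout, and it is at least as good as the first, because
\[
5K|h_j|^{1/K}+|h_j|\le5K+1 .
\]
Near a point of $S_j\cap\{|h_j|=3\}$ we have $e<|h_j|<4$. There the first pair is admissible throughout, and it is at least as good as the second, because
\[
5K|h_j|^{1/K}\ge5K+5\ge5K+1+|h_j| .
\]
These comparisons hold for either choice of the pair for $i$, and the same reasoning applies to $i$. Thus $Z$ is continuous and logarithmically subharmonic.

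On $\{\Re\zeta<T\}$, every admissible pair satisfies $|x_j-H_j|\le3$ and $0\le w_j\le15K$. Therefore $\bigl|Z-|H_i-H_j|\bigr|\le36K$. The function $u_{ij}=\log^+(Z/(40K))$ vanishes wherever $|H_i-H_j|\le2$, and
\[
u_{ij}\le\log^+|H_i-H_j|\le u_{ij}+\log(76K).\qedhere
\]
\end{proof}

The function $u_{ij}$ satisfies the hypotheses of Section 3. Write $B_{ij}(t)=\sup_{\Re\zeta<t}u_{ij}$. By \eqref{deltabounds}, for each fixed $\varepsilon\in(0,1)$,
\begin{equation}\label{Bdelta}
B_{ij}(t)=(1+o(1))\log\delta_t(i,j)\qquad\text{uniformly for }\varepsilon T\le t\le T .
\end{equation}

\subsection{Estimates on long and short ranges of scales}

\begin{proposition}\label{widths}
For every $l$ and all distinct $i,j\in I_l$,
\[
\nu_T(V_l)\ge\frac s\mu-o(1),\qquad\nu_T(D_{ij})\ge\frac s\sigma-2-o(1).
\]
\end{proposition}

\begin{proof}
Fix $\varepsilon\in(0,1)$. We apply Corollary~\ref{growth} with $\tau=\varepsilon T$ to two functions: the lift of $v$ to $L_1(V_l)$, extended by zero, and $u_{ij}$. In both cases $B(\tau)\ge1$ for large $T$, and
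\[
d\ge(1-\varepsilon-o(1))\sqrt s\,T .
\]
The bound on $d$ is immediate when $s=1$. Under \eqref{spiral}, the relation $\Im\zeta=(\kappa+o(1))\Re\zeta$ holds on $S_1$ as $\Re\zeta\to\infty$, since vertical segments in $S_1$ have length at most $2\pi$. It then holds on each $\widetilde\Gamma_l$, which lies in a translate of $S_1$, and hence on each $\widetilde X_l$ and each $S_j$. So $|\zeta|=(\sqrt s+o(1))\Re\zeta$ on these sets, and the bound on $d$ follows from the triangle inequality.

For the first function, \eqref{sequence} and \eqref{vbounds} now give $\mu\,\nu_T(V_l)\ge(1-\varepsilon)^2s-o(1)$. For the second, \eqref{area} and \eqref{deltabounds} give $\sigma(2+\nu_T(D_{ij}))\ge(1-\varepsilon)^2s-o(1)$. Since $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

On a short range of scales, we show that any large family of paths in one channel contains a pair with growth rate almost $1/2$.

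\begin{proposition}\label{shortrange}
For every $L\ge3$ there is $N_0=N_0(L)$ with the following property. If $0<t<t+L\le T$, then every subset of $I_l$ with more than $N_0$ elements contains distinct $i,j$ with
\[
B_{ij}(t+L)\ge e^{L/2-6}B_{ij}(t).
\]
\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$, with $2\pi/\eta$ an integer, be chosen below in terms of $L$. Take a grid of squares of side $\eta$ having $\Re\zeta=t+L-1$ as a grid line. Keep the squares contained in $\{t\le\Re\zeta\le t+L-1\}$; they cover $\{t+1<\Re\zeta<t+L-1\}$. Call their images in the $z$-plane \emph{cells}. There are at most $2\pi L/\eta^2$ cells.

Say that a cell \emph{separates} $i$ and $j$ if $D_{ij}$ occupies more than $2/3$ of its logarithmic area. Given three indices, each point belongs to at most two of the three corresponding sets $D_{ij}$. Hence no cell separates three indices pairwise. Color each separated pair by a cell that separates it. By Ramsey's theorem, there is $N_0$, depending only on $L$ and $\eta$, such that any set of more than $N_0$ indices contains a pair $i,j$ separated by no cell.

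For this pair, write $u=u_{ij}$ and $B=B_{ij}(t+L)$. We may assume $B>0$. The part of $S_i\cup S_j$ lying over any cell has area at most $\frac53\eta^2$. So at most one square over that cell has more than $5/6$ of its area in $S_i\cup S_j$. These exceptional squares have total area at most $2\pi L$.

On every other square $Q$, the function $u$ vanishes on at least $1/6$ of the area. Poincar\'e's inequality gives $\int_Qu^2\le C\eta^2\int_Q|\nabla u|^2$, with $C$ absolute. By \eqref{caccioppoli} and Chebyshev's inequality, the part of $\{u>e^{-L}B\}$ in these squares has area at most $16\pi C\eta^2e^{2L}$. We choose $\eta$ to make this at most $1$.

If $B_{ij}(t)\le e^{-L}B$, there is nothing to prove. Otherwise, apply Corollary~\ref{growth} to $(u-e^{-L}B)^+$ between $t$ and $t+L$. Here $|W_*|\le2\pi L+1$ and $d\ge L-2$, so
\[
B_{ij}(t)-e^{-L}B\le16B\exp\left(-\frac{\pi(L-2)^2}{2\pi L+1}\right)\le16e^{3-L/2}B .
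\]
Since $16e^3+1<e^6$, the result follows.
\end{proof}

\section{Applications to the number of asymptotic functions}

\subsection{The threshold $1/3$}
We keep Assumption~\ref{standing}. Let $m_1,\dots,m_k$ be the numbers of elements in the nonempty sets $I_l$. Thus $1\le k\le q$ and $m_1+\dots+m_k=n$.

\begin{proposition}\label{count}
With $w=s/\sigma-2$, we have
\begin{equation}\label{countgeneral}
\frac{ks}\mu+w\sum_{l=1}^k\left(2-\frac2{m_l}\right)\le2 .
\end{equation}
If the paths are pairwise disjoint outside some disc, then
\begin{equation}\label{countdisjoint}
\frac{ks}\mu+w(n-k)\le2 .
\end{equation}
\end{proposition}

\begin{proof}
Consider a channel containing $m\ge2$ paths, and let $D$ be the union of its sets $D_{ij}$. A point that is above $b$ of these paths and below the others belongs to exactly $b(m-b)\le m^2/4$ of the sets $D_{ij}$ with $i<j$. The paths have zero area, so Proposition~\ref{widths} gives
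\[
\frac{m^2}4\,\nu_T(D)\ge\binom m2w-o(1),\qquad\text{that is,}\qquad\nu_T(D)\ge\left(2-\frac2m\right)w-o(1).
\]
If the paths are disjoint, they are linearly ordered in the channel. The $m-1$ sets $D_{ij}$ belonging to consecutive paths are then disjoint, so $\nu_T(D)\ge(m-1)w-o(1)$.

The sets $D$ from different channels are disjoint, and they avoid the tracts by Lemma~\ref{samechannel}. We add their measures to those of $k$ tracts and use $\nu_T(\mathbb C)=2$.
\end{proof}

\begin{proof}[Proof of the bounds in Theorems~\ref{thmThird}, \ref{thmDisjoint}, and \ref{thmSpiral}]
We may assume $\mu<\infty$. In Theorem~\ref{thmThird}, take $\lambda=1/3$. The partition $n=m_1+\dots+m_k$ may depend on $\sigma$, but it is constant along some sequence $\sigma\downarrow\lambda$. So the inequalities of Proposition~\ref{count} hold for some partition with $w=s/\lambda-2$.

Suppose that $\lambda\le s/3$, so that $w\ge1$.

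\textbf{Case 1.} Every $m_l$ equals $1$. Then \eqref{countgeneral} gives $n=k\le2\mu/s$.

\textbf{Case 2.} Some $m_l=m$ is at least $2$. Each such $l$ contributes at least $1$ to the left side of \eqref{countgeneral}, and $ks/\mu>0$. Hence there is only one such $l$, and $ks/\mu\le2/m$. Consequently
\begin{equation}\label{km}
n=k+m-1\le km\le2\mu/s .
\end{equation}

For disjoint paths and any $\lambda\in(0,1/2)$, note that the left side of \eqref{countdisjoint} is affine in $k$. The inequality therefore holds with $k=n$ or with $k=1$. The first alternative is $n\le2\mu/s$. The second is
\begin{equation}\label{onechannel}
\frac s\mu+(n-1)\left(\frac s\lambda-2\right)\le2,\qquad\text{or equivalently}\qquad n\le\frac{1-\lambda/\mu}{1-2\lambda/s}.
\end{equation}

It remains to prove \eqref{meantype}. Take $s=1$ and a fixed $\sigma<1/3$, so that $w=1/\sigma-2>1$. In Case 2 the last inequality in \eqref{km} is now strict, so $\mu>n/2$ and \eqref{meantype} follows. In Case 1 there are at least $n$ tracts. For \emph{every} large $T$, one of them has $\nu_T(V_l)\le2/n$. Corollary~\ref{growth}, with $\tau$ large and fixed, then gives
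\[
\log M(e^T,f)+C\ge c\exp\left(\frac{n(T-\tau-2)^2}{2T}\right)\ge c'e^{nT/2},
\]
with positive constants independent of $T$.
\end{proof}

\subsection{Finiteness for every order below $1/2$}
When $w<1$, inequality \eqref{countgeneral} need not bound the $m_l$. We use Proposition~\ref{shortrange} instead. The pair that it provides changes from one range of scales to the next, and the following lemma accounts for this. Recall that an ultrametric is a metric satisfying $\alpha(i,j)\le\max\{\alpha(i,k),\alpha(k,j)\}$.

\begin{lemma}\label{entropy}
Let $\alpha_0\le\alpha_1\le\dots\le\alpha_P$ be integer-valued ultrametrics on a set $I$ with $m\ge2$ elements. Suppose that for each $p<P$, every subset with more than $N_0$ elements contains a pair on which $\alpha_{p+1}>\alpha_p$. Then
\[
\max\alpha_P\ge P\left(1-\frac{\log N_0}{\log m}\right).
\]
\end{lemma}

\begin{proof}
Let $b_\alpha(i,x)$ be the number of $j$ with $\alpha(i,j)\le x$, and define the entropy
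\[
\Psi(\alpha)=\sum_{i\in I}\sum_{x=0}^\infty\log\frac m{b_\alpha(i,x)} .
\]
Then $0\le\Psi(\alpha)\le(m\log m)\max\alpha$. It suffices to prove the following claim and sum it over consecutive pairs $\alpha_p,\alpha_{p+1}$.

\textbf{Claim.} Let $\alpha\le\beta$ be integer-valued ultrametrics on a set $I$ with $m\ge1$ elements. Let $\omega(I)$ be the largest size of a subset on which $\alpha=\beta$. Then
\[
\Delta(I):=\sum_{i\in I}\sum_{x=0}^\infty\log\frac{b_\alpha(i,x)}{b_\beta(i,x)}\ge m\log\frac m{\omega(I)} .
\]

We use induction on $m$, the case $m=1$ being trivial. Let $h=\max\beta\ge1$. Denote by $J$ the classes of the equivalence relation $\beta\le h-1$; they are proper subsets of $I$. Denote by $K$ the classes of $\alpha\le h-1$. Each $J$ lies in one such class $K(J)$.

For $i\in J$ and $x\le h-2$, restriction to $J$ leaves $b_\beta(i,x)$ unchanged and does not increase $b_\alpha(i,x)$. The term with $x=h-1$ equals $\log(\#K(J)/\#J)$ in $\Delta(I)$ and vanishes in $\Delta(J)$. Put $\omega_K=\max_{J\subset K}\omega(J)$. The induction hypothesis and the concavity of the logarithm give
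\[
\Delta(I)\ge\sum_J\left(\Delta(J)+\#J\,\log\frac{\#K(J)}{\#J}\right)
\ge\sum_K\#K\,\log\frac{\#K}{\omega_K}
\ge m\log\frac m{\sum_K\omega_K}.
\]
Between points of different classes $K$ we have $\alpha=\beta=h$. Hence $\sum_K\omega_K\le\omega(I)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of the bound in Theorem~\ref{thmFinite}]
We may work under Assumption~\ref{standing}, with $s=1$ and $\sigma=\lambda/2+1/4$. Fix $L$ so large that $c:=L/2-7>\sigma L$, and let $N_0=N_0(L)$.

Consider a set $I_l$ with $m\ge2$ elements. For large $t$, the function $\delta_t$ is a metric on $I_l$. Let $\delta_t^*(i,j)$ be the minimum, over chains in $I_l$ from $i$ to $j$, of the largest $\delta_t$-length of a step. Then $\delta_t^*$ is an ultrametric, it is nondecreasing in $t$, and $\delta_t/m\le\delta_t^*\le\delta_t$.

Fix $\varepsilon\in(0,1)$. For $0\le p\le P:=\lfloor(1-\varepsilon)T/L\rfloor$, set
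\[
t_p=\varepsilon T+pL,\qquad\alpha_p(i,j)=\left\lceil c^{-1}\log\log\delta_{t_p}^*(i,j)\right\rceil\quad(i\ne j),
\]
and $\alpha_p(i,i)=0$. For large $T$ these form a nondecreasing sequence of integer-valued ultrametrics. By \eqref{Bdelta},
\[
\log\log\delta_{t_p}^*(i,j)=\log B_{ij}(t_p)+o(1)
\]
uniformly in $p$. Thus any pair provided by Proposition~\ref{shortrange} at $t=t_p$ satisfies $\alpha_{p+1}(i,j)\ge\alpha_p(i,j)+1$, and Lemma~\ref{entropy} applies. By \eqref{deltabounds}, $\max\alpha_P\le\sigma T/c+O(1)$. Letting $T\to\infty$ and then $\varepsilon\to0$, we obtain
\[
1-\frac{\log N_0}{\log m}\le\frac{\sigma L}c<1 .
\]
So all the $m_l$ are bounded by a number $m_*$ depending only on $\lambda$.

Put $w=1/\sigma-2>0$. If $\mu\ge m_*/w$, then $(m_l-1)/\mu\le w(2-2/m_l)$ for every $l$, and \eqref{countgeneral} gives $n\le2\mu$. Otherwise $n\le km_*\le2\mu m_*\le2m_*^2/w$. We may take $N(\lambda)=\max\{1,2m_*^2/w\}$.
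\end{proof}

\subsection{Sharpness}
The examples are built from functions of Mittag-Leffler type. We remove the large error term with a rapidly growing multiplier, a standard device in approximation on angles that goes back to Keldysh; see \cite{Mergelyan}.

\begin{proposition}\label{examples}
Let $\kappa\in\mathbb R$, $s=1+\kappa^2$, and $0<\rho<\infty$. Let $\lambda_1,\lambda_2,\dots$ be a nonempty finite or infinite sequence in $(0,1/2)$ with
\begin{equation}\label{budget}
\frac s\rho+\sum_j\left(\frac s{\lambda_j}-2\right)\le2 .
\end{equation}
Then there is an entire function of order $\rho$ with distinct asymptotic functions $a_0=0,a_1,a_2,\dots$, where $a_j-a_{j-1}$ has order $\lambda_j$. The convergence takes place along disjoint curves of the form $\arg z=\kappa\log|z|+\text{const}$.
\end{proposition}

\begin{proof}
Write $t=\Re\zeta$ and $\varphi=\Im\zeta-\kappa t$, so that $(1-i\kappa)\zeta=st+\kappa\varphi+i\varphi$. In the $z$-plane, $\varphi$ is defined modulo $2\pi$. Set
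\[
\beta=\frac{\pi s}{2\rho},\qquad\varphi_0=\beta,\qquad\varphi_j=\varphi_{j-1}+\pi\left(\frac s{\lambda_j}-2\right).
\]
By \eqref{budget}, we have $\rho>1/2$ and $\varphi_0<\varphi_1<\dots\le2\pi-\beta$. If $g$ is continuous and $g=O((1+|z|)^{-3})$, then its Cauchy transform $\mathcal Cg=g*\frac1{\pi z}$ is continuous, tends to $0$ at infinity, and satisfies $\bar\partial\mathcal Cg=g$.

\emph{Step 1: model functions.} Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Given $p>0$ and an interval $(\varphi_-,\varphi_+)$ of length $\pi s/p$ with midpoint $\varphi_c$, define
\begin{gather*}
\xi(\zeta)=\exp\Bigl(\frac ps\bigl((1-i\kappa)\zeta-i\varphi_c\bigr)\Bigr),\\
Y(\zeta)=e^{\xi(\zeta)-(p+2)\zeta}\,\chi(t)\,\chi\bigl(e^{pt}(\varphi-\varphi_-)\bigr)\,\chi\bigl(e^{pt}(\varphi_+-\varphi)\bigr).
\end{gather*}
Then $Y$ is smooth and vanishes outside the half-strip $\{t>0,\ \varphi_-<\varphi<\varphi_+\}$. In this half-strip, $|\xi|$ is comparable to $e^{pt}$, and $\arg\xi=\frac ps(\varphi-\varphi_c)$ ranges over $(-\pi/2,\pi/2)$. Where one of the last two cutoffs has nonzero gradient, $\varphi$ is within $e^{-pt}$ of an endpoint, so $\Re\xi$ is bounded. These gradients are $O(e^{pt})$. Therefore $\partial Y/\partial\bar\zeta=O(e^{-2t})$.

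The function $y(z)=\sum_{e^\zeta=z}Y(\zeta)$ is smooth on $\mathbb C$, and $\bar\partial y=O((1+|z|)^{-3})$. Thus $y-\mathcal C\bar\partial y$ is entire, has order at most $p$, and differs from $y$ by $o(1)$.

Let $E$ be the entire function obtained from $p=\rho$ and the interval $(-\beta,\beta)$. It tends to $0$ uniformly for $\beta\le\varphi\le2\pi-\beta$. For $|\varphi|\le\beta/2$ and large $|z|$, it satisfies $|E|\ge\exp(c|z|^\rho)$ with $c>0$. In particular, $E$ has order $\rho$.

Let $Y_j$, $y_j$, and the entire function $b_j$ be obtained from $p=\lambda_j$ and the interval $(\varphi_{j-1},\varphi_j+2\pi)$, which has length $\pi s/\lambda_j$. If $\varphi_j\le\varphi\le\varphi_{j-1}+2\pi$, then no other lift of $e^\zeta$ lies in the half-strip, so
\begin{equation}\label{onelift}
y_j(e^\zeta)=Y_j(\zeta).
\end{equation}
This range contains the midpoint of the interval. Hence $b_j$ has order exactly $\lambda_j$.

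\emph{Step 2: passing from $0$ to $b_j$.} Let $\psi$ be smooth, equal to $1$ on $(-\infty,2\pi-\beta/2]$ and to $0$ on $[2\pi,\infty)$. Using the lift with $0\le\varphi<2\pi$, define $g_j(e^\zeta)=\psi(\varphi)Y_j(\zeta)$. This is a smooth function on $\mathbb C$. It vanishes for $0\le\varphi\le\varphi_{j-1}$, and by \eqref{onelift} it equals $y_j$ for $\varphi_j\le\varphi\le2\pi-\beta$.

Separating the term that contains $\psi'$, we can write $\bar\partial g_j=e_j+e_j'$ with $e_j,e_j'$ smooth, where $e_j=O((1+|z|)^{-3})$ and $e_j'=O(\exp(C_j|z|^{\lambda_j}))$. We can arrange that $e_j'$ is supported where $2\pi-\beta/2\le\varphi\le2\pi$ and $|z|$ is so large that the lower bound for $|E|$ applies. Since $\lambda_j<\rho$, we have $e_j'/E=O((1+|z|)^{-3})$. Hence
\[
f_j=g_j-\mathcal Ce_j-E\,\mathcal C(e_j'/E)
\]
is entire, and $|f_j|\le C_j'(\exp(|z|^\rho)+|E|)$. Moreover, uniformly as $z\to\infty$,
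\[
f_j\to0\quad\text{for }\beta\le\varphi\le\varphi_{j-1},\qquad f_j-b_j\to0\quad\text{for }\varphi_j\le\varphi\le2\pi-\beta .
\]

\emph{Step 3: summation.} Choose $c_j>0$ so small that $c_jC_j'\le2^{-j}$, and so that $c_j|f_j|\le2^{-j}$ for $\beta\le\varphi\le\varphi_{j-1}$. By avoiding finitely many values of each $c_j$, we can also make the functions $a_j=\sum_{i\le j}c_ib_i$, $j\ge0$, distinct. Then $f=\sum_jc_jf_j$ is entire of order at most $\rho$. On the curve $\varphi=\varphi_j$,
\[
f-a_j=\sum_{i\le j}c_i(f_i-b_i)+\sum_{i>j}c_if_i\to0
\]
by dominated convergence. The same holds for $f+E$, and at least one of $f$ and $f+E$ has order exactly $\rho$.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems~\ref{thmThird}, \ref{thmFinite}, and \ref{thmDisjoint}]
We apply Proposition~\ref{examples} with $\kappa=0$, so that the curves are rays. For Theorem~\ref{thmThird}, take the single value $\lambda_1=\lambda$ and $1/\rho=4-1/\lambda$. For Theorem~\ref{thmFinite}, take
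\[
1/\lambda_j=2+2^{-j}(2-1/\rho),\qquad j\ge1 .
\]
For Theorem~\ref{thmDisjoint}, suppose first that $n\le(1-\lambda/\mu)/(1-2\lambda)$. By the equivalence in \eqref{onechannel}, we may take $\rho=\mu$ and $\lambda_1=\dots=\lambda_{n-1}=\lambda$. If instead $n\le2\mu$, we use the classical example $\int_0^z\omega^{-n/2}\sin(\omega^{n/2})\,d\omega$. It has order $n/2$, and it has $n$ distinct asymptotic values along the rays $\arg z=2\pi j/n$.
\end{proof}

\end{document}
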